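# The multidimensional Szemerédi theorem with intersective polynomial differences

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any number of commuting transformations and any non-constant integer polynomial $p$, we express the limit of the averages of $T_1^{p(n)}f_1\cdots T_k^{p(n)}f_k$ through linear averages. It follows that a set of positive density in an integer lattice contains a copy of every finite configuration, dilated by a non-zero value of any given non-constant intersective polynomial. This settles the equal-polynomial case of a conjecture of Bergelson, Leibman and Lesigne, previously known only for $k\le2$.

## 1. Introduction

Polynomials $p_1,\dots,p_k\in\mathbb Z[n]$ are *jointly intersective* if they have a common root modulo every integer, or equivalently in the profinite completion $\widehat{\mathbb Z}$. Bergelson, Leibman and Lesigne [BLL, Conjecture 6.3] conjectured that in this case

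$$\liminf_{N\to\infty}\frac1N\sum_{n\le N}\mu\big(A\cap T_1^{-p_1(n)}A\cap\dots\cap T_k^{-p_k(n)}A\big)>0$$

for all commuting invertible measure-preserving transformations $T_i$ of a probability space $(X,\mu)$ and all $A$ with $\mu(A)>0$. See also [Ku, Problem 38]. The conjecture is known for:

- polynomials with a common integer root (Furstenberg–Katznelson [FuK], Bergelson–Leibman [BL]);
- powers of one transformation (Frantzikinakis [Fr] in special cases, [BLL] in general);
- $k=2$ (Frantzikinakis–Kuca [FKu]);
- pairwise independent polynomials (Frantzikinakis–Sclosa [FS]).

Frantzikinakis and Sclosa note that it remains open even for three equal polynomials. They single out the equal-polynomial case as the likely missing step towards the full conjecture. We settle that case for every $k$.

**Theorem 1.** Let $T_1,\dots,T_k$ be as above and let $f_i\in L^\infty(\mu)$. The $L^2$-limit

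$$\Phi(a)=\lim_{j\to\infty}\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{i=1}^kT_i^{a+j!n}f_i$$

exists uniformly in $a\in\widehat{\mathbb Z}$ and is continuous in $a$. (The inner limit depends only on $a \bmod j!$.) For every non-constant $p\in\mathbb Z[n]$,

$$\lim_{N\to\infty}\frac1N\sum_{n\le N}\prod_{i=1}^kT_i^{p(n)}f_i=\int_{\widehat{\mathbb Z}}\Phi(p(z))\,dz. \tag{1}$$

In particular, if $W$ is sufficiently divisible, the limits along $Wq(n)$ and along $Wn$ are close, uniformly over all non-constant $q\in\mathbb Z[n]$.

**Theorem 2.** The conjecture holds when $p_1=\dots=p_k=p$. Consequently, let $p$ be non-constant and intersective, let $E\subseteq\mathbb Z^e$ have positive upper Banach density, and let $v_1,\dots,v_k\in\mathbb Z^e$. Then $E$ contains a configuration

$$x,\ x+p(n)v_1,\ \dots,\ x+p(n)v_k,\qquad p(n)\ne0.$$

For example, every dense subset of $\mathbb Z^2$ contains the vertices of an axis-parallel square with side of the form $(n^3-19)(n^2+n+1)$.

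**Corollary 3.**

1. Formula (1) and Theorem 2 also hold for polynomials in several variables.
2. Formula (1) holds for averages over primes $n$, with $\widehat{\mathbb Z}$ replaced by $\widehat{\mathbb Z}^\times$. Hence $n$ can be taken prime in Theorem 2 if $p$ has a root in $\widehat{\mathbb Z}^\times$.

We do not treat families that mix proportional and independent polynomials, and we obtain no quantitative bounds.

**Method.** Our restriction of $p$ to progressions follows Lê's work on intersective differences in the primes [Lê]. Lê fixes a profinite root and passes to Lucier's auxiliary polynomials [Lu], which are rescalings of $p(r_W+Wn)$. He proves estimates uniform in $W$, and transfers a theorem from a dense model once $W$ has absorbed the local obstructions. Here the sparse object is the set of differences, and the dense theorem is that of Furstenberg and Katznelson. Comparisons with linear averages were also used in [Fr] and [FKu].

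Lê's Fourier-analytic transference does not apply to our averages. We instead encode the polynomial and linear averages as two measures on one space, and compare them along a tower of box factors. Nilsequences handle a single direction (§5). Van der Corput's inequality separates different directions (§§6–7). The remaining factors are compact extensions, and §8 passes through them without an inverse theorem. That step adapts the idea behind Furstenberg's unique ergodicity criterion for skew products.

## 2. Tools

Functions are real and probability spaces are standard. No ergodicity is assumed. We write $\mathbb E_u$ for a limit of averages along a Følner sequence, and $E(\cdot|\cdot)$ for conditional expectation.

Polynomial multiple averages of commuting transformations, in any number of variables, converge in $L^2$ along every Følner sequence [W, ZK]. Such limits are therefore independent of the sequence, and iterated limits may be taken in any order. We use this freely.

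**Box factors** [H, CZ, TZ]. Let a countable abelian group act on $(\Omega,\lambda)$ by maps $\tau_u$, and let $\mathcal H=(\Gamma_1,\dots,\Gamma_t)$ be a tuple of subgroups. The *cube measure* on $\Omega^{\{0,1\}^t}$ is formed by successive relative products over the sets invariant under the diagonal actions of $\Gamma_1,\dots,\Gamma_t$. It is preserved by $\Gamma_i$ acting on either face $\{\omega_i=0\}$ or $\{\omega_i=1\}$. Its faces carry the cube measures of the corresponding subtuples. Put

$$\|f\|_{\mathcal H}^{2^t}=\int\prod_\omega f(z_\omega),\qquad \mathcal D_{\mathcal H}(g)=E\Big(\prod_{\omega\ne0}g_\omega(z_\omega)\,\Big|\,z_0\Big).$$

We call $\mathcal D_{\mathcal H}(g)$ a *dual function*, with bounded *inputs* $g_\omega$. These functions span a dense subspace of $L^2(\mathcal Z_{\mathcal H})$ for a factor $\mathcal Z_{\mathcal H}$.

**(B1)** We have $\|f\|_{\mathcal H}=0$ if and only if $E(f|\mathcal Z_{\mathcal H})=0$. The seminorm is at most the $L^{2^t}$ norm and does not depend on the order of the subgroups. It does not decrease when a subgroup is appended or shrunk. Also

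$$\|f\|_{\mathcal H}^{2^t}=\mathbb E_{u\in\Gamma_t}\|f\cdot\tau_uf\|_{\Gamma_1,\dots,\Gamma_{t-1}}^{2^{t-1}}.$$

**(B2)** Let $|g_i|\le1$. If each $g_i$ is $\Gamma_i$-invariant, then $|\int f\prod g_i|\le\|f\|_{\mathcal H}$. For commuting $\mathbb Z^e$-actions $S_i$ and arbitrary such $g_i$, we have $|\mathbb E_u\int f\prod S_i^ug_i|\le\|f\|_{S_1,\dots,S_t}$.

**(B3)** Let $\mathcal Y$ be a factor. Dual functions with $\mathcal Y$-measurable inputs are $\mathcal Y$-measurable. The projection onto $\mathcal Z_{\mathcal H}$ preserves $L^2(\mathcal Y)$, and $\mathcal Y\cap\mathcal Z_{\mathcal H}$ is the box factor of $\mathcal Y$. If $f$ is measurable for this intersection, then $f(z_0)$ equals almost everywhere a $\bigotimes_{\omega\neq0}\mathcal Y$-measurable function of the other vertices.

**(B4)** The average of $\prod_{\omega\ne0}g_\omega(z_\omega)$ over the actions on all the faces $\{\omega_i=1\}$ is $\mathcal D_{\mathcal H}(g)(z_0)$.

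**(B5)** (Tao–Ziegler concatenation.) $\mathcal Z_{(\Gamma_i)_i}\cap\mathcal Z_{(\Gamma'_l)_l}\subseteq\mathcal Z_{(\Gamma_i+\Gamma'_l)_{i,l}}$.

**Compact extensions** [Fu, Zi, J]. For an action of a countable abelian group and a factor $\mathcal Y$, there is a factor $\mathcal C\supseteq\mathcal Y$ such that $L^2(\mathcal C)$ equals each of the following.

**(C1)** The orthogonal complement of the bounded $f$ with $\mathbb E_u\|E(f\cdot\tau_uf|\mathcal Y)\|_2^2=0$.

**(C2)** The set of $f$ with this property: for each $\varepsilon>0$ there are bounded $g_1,\dots,g_l$ such that every $\tau_uf$ is within $\varepsilon$ in $L^2$ of some $\sum c_ig_i$, with $\mathcal Y$-measurable $|c_i|\le1$.

**(C3)** The closed span of the invariant closed $L^\infty(\mathcal Y)$-modules of finite rank.

**Nilsequences.**

**(N1)** Let $S$ be one transformation and let $f$ be bounded and $\mathcal Z_{S,\dots,S}$-measurable. Then $f$ is an $L^1$-limit of functions $f'$ with $\|f'\|_\infty\le\|f\|_\infty$ such that $i\mapsto f'(S^iy)$ is a nilsequence for almost every $y$ ([HK], [CFH, Proposition 3.1]).

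**(N2)** In a totally ergodic nilsystem, $S^{q(n)}y$ is equidistributed for every $y$ and every non-constant $q\in\mathbb Z[n]$ [FKr]. Every orbit closure in a nilsystem splits into finitely many nilsystems that are totally ergodic for a common power of $S$.

## 3. Profinite continuity

**Lemma 4.** Let $c(u)=\int\prod_{i=0}^rS_i^uf_i\,d\mu$, where the $S_i$ are commuting $\mathbb Z^t$-actions and the $f_i$ are bounded. There is a continuous function $\bar c$ on $\widehat{\mathbb Z}^t$ such that the average of $c$ on any finite-index coset equals the mean of $\bar c$ on its closure.

*Proof.* We adapt Host's convergence argument [H]. The property is preserved by linear combinations and uniform limits. It can be checked separately on the cosets of any $W\mathbb Z^t$.

We induct on $r$, the case $r=0$ being trivial. We may assume that $S_0$ is the identity. Let $\mathcal Z_W$ be the box factor of $S_1,\dots,S_r$ restricted to $W\mathbb Z^t$. These factors increase along $W=j!$. If $f_0$ is orthogonal to all of them, every coset average vanishes by (B2). By approximation we may therefore assume that $f_0$ is a dual function for one $W$. Passing to a coset and renaming, we may take $W=1$.

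On the cube space let $S_i^*$ act by $S_i$ on the face $\{\omega_i=0\}$. Then

$$c(u)=\int\prod_{\omega\ne0}g_\omega(x_\omega)\prod_{i=1}^rf_i(S_i^ux_0).$$

Each $g_\omega(x_\omega)$ is invariant under some $S_i^*$, and can be absorbed into the $i$-th function. This leaves $r$ functions, so induction applies. ∎

## 4. Two measures

Fix $|f_0|,\dots,|f_k|\le1$, let $T_0$ be the identity, and put $c(m)=\int\prod_{i=0}^kT_i^mf_i\,d\mu$. Write $T^v=\prod_{i=1}^k T_i^{v_i}$ for $v\in\mathbb Z^k$.

Let $W_j=j!$. Fix $d\ge1$, integers $a_j$, and polynomials $q_j\in a_j+W_j^2\mathbb Z[n]$ of degree $d$. Until §9, $\lim_j$ is taken along a fixed non-principal ultrafilter. Put $a=\lim_ja_j\in\widehat{\mathbb Z}$. Our main task is to prove the following.

**Proposition 5.** $\lim_j\mathbb E_nc(q_j(n))=\bar c(a)$.

### The space

Introduce a variable $m$ and *parameters* $h_1,h_2,\dots$. Let $\Omega$ be a product of copies of $[-1,1]$, with one coordinate for each formal symbol

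$$T^{mv_0+h_1v_1+\dots+h_tv_t}f_i\qquad(v_l\in\mathbb Z^k).$$

Let $\mathcal P$ be the algebra of polynomials in these coordinates. Giving $m$ and $h$ integer values turns $P\in\mathcal P$ into a function $P(m,h)\in L^\infty(\mu)$. Put $c_P(m,h)=\int P(m,h)\,d\mu$. Using Lemma 4, define probability measures on $\Omega$ by

$$\lambda(P)=\lim_j\mathbb E_{m\in a_j+W_j\mathbb Z}\,\mathbb E_{h\in W_j\mathbb Z^t}\,c_P(m,h)=\bar c_P(a,0),$$

$$\lambda'(P)=\lim_j\mathbb E_n\,\mathbb E_{h\in W_j\mathbb Z^t}\,c_P(q_j(n),h).$$

Both are invariant under unimodular changes of finitely many parameters.

Let $G=\mathbb Z\times\mathbb Z^k$ and $V=\{0\}\times\mathbb Z^k$. For $H\le G$ let $\mathbf H=\bigoplus_lh_lH$. The group $\mathbf G$ acts on $\Omega$ by permuting coordinates, according to

$$(\tau_{h_l(b,v)}P)(m,h)=T^{h_lv}P(m+bh_l,h).$$

The measure $\lambda$ is $\mathbf G$-invariant, and $\lambda'$ is $\mathbf V$-invariant. If $\gamma\in\mathbf G\setminus\mathbf V$ involves only parameters absent from $P$, then

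$$\lambda'(\tau_\gamma P)=\lambda(P). \tag{2}$$

Indeed, averaging first over the parameters gives a mean of $\bar c_P$ on a coset, and these cosets shrink to $(a,0)$ uniformly in $n$.

All factors of $\Omega$ below are factors of the $\mathbf G$-system $(\Omega,\lambda)$. For a tuple $\mathcal H=(H_1,\dots,H_t)$ of subgroups of $G$, the symbols $\mathcal Z_{\mathcal H}$ and $\|\cdot\|_{\mathcal H}$ refer to $(\mathbf H_1,\dots,\mathbf H_t)$.

### Dual functions

A *generic element* of $H$ is a sum $h_{l_1}u_1+\dots+h_{l_r}u_r$, where $u_1,\dots,u_r$ is a basis of $H$. Its parameters are always distinct and *fresh*: they are not used by the inputs or by the other generic elements in the expression. For generic elements $\gamma_i$ of $H_i$ and inputs $F_\omega\in\mathcal P$, define the *corner product*

$$C_\gamma(F)=\prod_{\omega\in\{0,1\}^t\setminus\{0\}}\tau_{\omega\cdot\gamma}F_\omega .$$

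For disjoint fresh tuples $\gamma^{(1)},\gamma^{(2)},\dots$, the functions $C_{\gamma^{(i)}}(F)$ are exchangeable under both measures. Their Cesàro averages therefore converge in $L^2(\lambda)$ and in $L^2(\lambda')$. Call the limits $\mathcal D_{\mathcal H}(F)$ and $\mathcal D'_{\mathcal H}(F)$. For $Q\in\mathcal P$ and fresh $\gamma$,

$$\int Q\,\mathcal D'_{\mathcal H}(F)\,d\lambda'=\lambda'(Q\,C_\gamma(F)),$$

and likewise for $\lambda$.

This notation agrees with §2. To see this, average a polynomial over fresh generic translates in $\mathbf H$. The $L^2(\lambda)$-limit lies in the closed convex hull of its orbit. It is $\mathbf H$-invariant, because $\gamma\mapsto\gamma+u$ is a unimodular change of parameters when $\gamma$ is fresh for $u\in\mathbf H$. So it is the projection onto the invariant functions. Repeating the argument on successive cube spaces shows that the cube measure is

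$$\textstyle\bigotimes F_\omega\mapsto\lambda\big(\prod_\omega\tau_{\omega\cdot\gamma}F_\omega\big).$$

By this formula and Lemma 4, $\mathcal Z_{\mathcal H}$ is unchanged when $H_i$ is replaced by its saturation $G\cap\mathbb QH_i$.

Call a subgroup *admissible* if it is saturated and not contained in $V$. Call a tuple admissible if all its members are. For admissible $\mathcal H$, (2) gives

$$\|\mathcal D'_{\mathcal H}(F)\|_{L^2(\lambda')}\le\|F_\omega\|_{L^2(\lambda)}\prod_{\eta\ne\omega}\|F_\eta\|_\infty. \tag{3}$$

Thus $\mathcal D'_{\mathcal H}$ extends by bounded approximation to inputs in $L^\infty(\lambda)$, and (3) persists.

For both $\mathcal D$ and $\mathcal D'$, a product of dual functions is a dual function for the concatenated tuple, with input $1$ at the mixed vertices.

### Good sets of tuples

Call a set $\mathfrak S$ of admissible tuples *good* if

$$\int\prod_{\mathcal H\in\mathfrak S_0}\mathcal D'_{\mathcal H}(g^{\mathcal H})\,d\lambda'=\int\prod_{\mathcal H\in\mathfrak S_0}\mathcal D_{\mathcal H}(g^{\mathcal H})\,d\lambda$$

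for every finite $\mathfrak S_0\subseteq\mathfrak S$ and all inputs $g^{\mathcal H}_\omega\in L^\infty(\mathcal Z_{\mathcal H})$. Put $\mathcal Y_{\mathfrak S}=\bigvee_{\mathcal H\in\mathfrak S}\mathcal Z_{\mathcal H}$.

**Lemma 6.** Let $\mathfrak S$ be good and $\mathcal Y=\mathcal Y_{\mathfrak S}$. For every admissible tuple $\mathcal L$ and all inputs $y_\omega\in L^\infty(\mathcal Y)$,

$$\int\mathcal D'_{\mathcal L}(y)\,d\lambda'=\int\mathcal D_{\mathcal L}(y)\,d\lambda. \tag{4}$$

Hence $\mathcal D_{\mathcal L}(y)\mapsto\mathcal D'_{\mathcal L}(y)$ extends to an integral-preserving algebra homomorphism $\rho:L^\infty(\mathcal Y)\to L^\infty(\lambda')$.

*Proof.* By (3), (B3) and multilinearity, we may assume that each $y_\omega$ is a product of functions $\mathcal D_{\mathcal H}(g)$, with $\mathcal H\in\mathfrak S$ and $\mathcal Z_{\mathcal H}$-measurable inputs. List all the dual functions that occur as $\mathcal D_{\mathcal H(\alpha)}(g^\alpha)$, located at the vertices $\omega(\alpha)$.

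We may also assume that the $g^\alpha_\eta$ are invariant under finite permutations of the parameters beyond some $h_t$. Indeed, these permutations preserve each $\mathcal Z_{\mathcal H}$, and the projections onto their invariant functions converge strongly to the identity as $t\to\infty$.

Choose generic tuples $\gamma$ for $\mathcal L$ and $\delta^\alpha$ for $\mathcal H(\alpha)$, using parameters beyond $h_t$. Put

$$g_\eta^{\mathcal H}=\prod_{\alpha:\,\mathcal H(\alpha)=\mathcal H}\tau_{\omega(\alpha)\cdot\gamma+\eta\cdot\delta^\alpha}\,g^\alpha_\eta\in L^\infty(\mathcal Z_{\mathcal H}).$$

We claim that

$$\int\mathcal D'_{\mathcal L}(y)\,d\lambda'=\int\prod_{\mathcal H}\mathcal D'_{\mathcal H}(g^{\mathcal H})\,d\lambda', \tag{5}$$

and likewise without primes.

First consider (5) for arbitrary polynomials $g^\alpha_\eta$ not involving $\gamma$ or any $\delta^\alpha$. The left side is then

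$$\lambda'\Big(\prod_{\alpha,\eta}\tau_{\omega(\alpha)\cdot\gamma+\eta\cdot\delta^\alpha}g^\alpha_\eta\Big).$$

The right side is the same expression with $\delta^\alpha$ replaced by $\delta^\alpha+\beta^{\mathcal H(\alpha)}$, for further generic tuples $\beta^{\mathcal H}$. This is a unimodular change of parameters, so the two sides agree.

By their permutation invariance, our actual inputs are bounded $L^2(\lambda)$-limits of such polynomials. So (3) gives (5). Goodness now gives (4).

The dual functions with inputs in $L^\infty(\mathcal Y)$ span a dense subalgebra of $L^2(\mathcal Y)$. By (4), their joint moments equal those of their primed versions. So the joint distributions agree, which yields $\rho$. ∎

## 5. One direction

We need an auxiliary system. For a finite-index lattice $\Lambda$ of parameter values, consider the functions $T^{v_0+h_1v_1+\cdots}f_i$. Their joint moments under $\mathbb E_{h\in\Lambda}\int d\mu$ define a probability space $X_\Lambda$. The maps $T^v$ and the shifts of $h$ by elements of $\Lambda$ act on it, commute and preserve the measure. For each integer $m$, $P(m,\cdot)$ is a function on $X_\Lambda$. We write $X_j$ for the space in which every parameter ranges over $W_j\mathbb Z$.

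Let $C_\gamma(F)$ be a corner product. Group its factors by the first index $l$ with $\omega_l=1$, so that $C_\gamma(F)=\prod_lP_l$. Suppose that $(b,v)\in H_l$ and that $\sigma_l$ is a parameter shift adding $W(b,v)$ to $\gamma_l$. Then

$$\sigma_l^i\,P_l(m,\cdot)=T^{Wiv}P_l(m+Wbi,\cdot). \tag{6}$$

Fix an admissible $H$, and put $\mathcal N_H=\bigvee_s\mathcal Z_{H,\dots,H}$, with $s$ copies of $H$. Let $\mathcal P_H$ consist of the linear combinations of corner products with a common tuple $\gamma$ of generic elements of $H$. For fixed $\gamma$ these combinations form an algebra, preserved by translations not involving $\gamma$. We call the parameters of $\gamma$ the *corner parameters*.

**Lemma 7.** For $P\in\mathcal P_H$ and any finite-index lattices $\Lambda_j\subseteq W_j\mathbb Z^t$,

$$\lim_j\mathbb E_n\mathbb E_{h\in\Lambda_j}c_P(q_j(n),h)=\lambda(P).$$

*Proof.* Call a bounded sequence $\psi$ *tame* if, for every non-constant $q\in\mathbb Z[n]$, the following Cesàro limits exist and satisfy

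$$\mathbb E_n\psi(q(n))=\lim_{Q\to\infty}\mathbb E_n\mathbb E_i\,\psi(q(n)+Q!\,i).$$

Tameness can be checked on residue classes. It is preserved by uniform limits and by integrals of uniformly bounded families. Nilsequences are tame by (N2).

It suffices to show that $\psi(m)=\mathbb E_{h\in\Lambda}c_P(m,h)$ is tame for each $\Lambda$. The $j$-th average in the lemma is then a limit of means of $\bar c_P$ on subsets of $(a_j+W_j\widehat{\mathbb Z})\times W_j\widehat{\mathbb Z}^t$. These tend to $\bar c_P(a,0)$.

Assume that $P=C_\gamma(F)$, where $\gamma$ has length $s\ge2$. Choose $(b,v)\in H$ with $b>0$, and $W$ with $W\mathbb Z^t\subseteq\Lambda$. The shifts $\sigma_1,\dots,\sigma_s$ in (6) define a $\mathbb Z^s$-action $\sigma$ on $X_\Lambda$.

Fix $m_0$ and put $\xi_\omega=(\tau_{\omega\cdot\gamma}F_\omega)(m_0,\cdot)$. On the factor generated by $\xi_\omega$, the map $\sigma^u$ acts as $S_\omega^{\omega\cdot u}$ for a single transformation $S_\omega$. By (6),

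$$\psi(m_0+Wbi)=\int\prod_{\omega\ne0}S_\omega^i\xi_\omega .$$

For distinct non-zero $\omega,\eta\in\{0,1\}^s$ there is $u\in\mathbb Z^s$ with $\omega\cdot u=1$ and $\eta\cdot u=0$. By (B2), we can therefore replace each $\xi_\omega$ by its projection onto a factor $\mathcal Z_{S_\omega,\dots,S_\omega}$ of its own system.

By (N1), $i\mapsto\psi(m_0+Wbi)$ is then a uniform limit of integrals of uniformly bounded families of nilsequences. So it is tame. ∎

In particular, $\lambda'=\lambda$ on $\mathcal P_H$. By (3), identity (4) therefore holds for $\mathcal L=(H,\dots,H)$ with arbitrary inputs. As before, we obtain an integral-preserving homomorphism

$$\rho_H:L^\infty(\mathcal N_H)\to L^\infty(\lambda'),\qquad \rho_H\mathcal D_{H,\dots,H}(g)=\mathcal D'_{H,\dots,H}(g).$$

If $F\in L^\infty(\mathcal N_H)$ and $|F|\le1$, there are $P_i\in\mathcal P_H$ with

$$|P_i|\le2,\qquad P_i\to F\text{ in }L^2(\lambda),\qquad P_i\to\rho_HF\text{ in }L^2(\lambda'). \tag{7}$$

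To construct them, approximate $F$ by combinations of dual functions with polynomial inputs, and approximate these by their defining Cesàro averages. Then compose with a polynomial that approximates truncation to $[-1,1]$. The corner parameters can be chosen to avoid any given finite set.

## 6. Van der Corput estimates

We use Bergelson's PET induction [B], taking care of uniformity in the coefficients. Part (a) below is a version of an estimate in [FHK]. For a uniformly bounded sequence of functions $A(n)$, put

$$\|A\|_{U^s}^{2^s}=\mathbb E_{t\in\mathbb Z^s}\mathbb E_n\int\prod_{\omega\in\{0,1\}^s} A(n+\omega\cdot t).$$

We only use sequences built from polynomial multiple averages, so all limits exist and commute.

**Lemma 8.** Let $U$ be a measure-preserving $\mathbb Z^e$-action. Let $p_1,\dots,p_r\in\mathbb Z[n]^e$ have degree at most $d$, and let $|g_l|\le1$.

(a) There is $s=s(r,d)$ such that, if every $A(n)$ is $U$-invariant,

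$$\Big|\mathbb E_n\int A(n)\prod_lU^{p_l(n)}g_l\Big|\le\|A\|_{U^s}.$$

(b) Let $K\le\mathbb Z^e$ be saturated, let $w_1,\dots,w_r\in\mathbb Z^e\setminus K$, and let $\varepsilon>0$. There are a constant $C$ and a finite set $\mathcal W$ of tuples from $\mathbb Z^e\setminus K$, depending only on $d,K,(w_l),\varepsilon$, with the following property. If $\kappa$ is a non-zero integer, each $p_l$ is non-constant with leading coefficient $\kappa w_l$, and $|F|\le1$, then

$$\Big|\mathbb E_n\int F\prod_lU^{p_l(n)}g_l\Big|\le\varepsilon+C\sum_{(u_1,\dots,u_s)\in\mathcal W}\|F\|_{U^{\kappa u_1},\dots,U^{\kappa u_s}}.$$

*Proof.* Write either average as

$$I=\mathbb E_n\int A(n)\prod_{p\in\mathcal F}U^{p(n)}g_p,$$

with $A=1$ in (b). Merge polynomials that differ by constants.

Choose a *pivot* $p_*\in\mathcal F$. The *weight* lists, for $i=d,\dots,1$, the number of distinct leading coefficients among those $p-p_*$ that have degree $i$. Order weights lexicographically.

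Subtract $p_*$ from every member. For every $M$, Cauchy–Schwarz and van der Corput's inequality give

$$|I|^2\le M^{-2}\sum_{1\le t,t'\le M}|I_{t-t'}|. \tag{8}$$

Here $I_t$ is formed with the sequence $A(n)A(n+t)$ and the family

$$\mathcal F_t=\{p(n),\,p(n+t):p\in\mathcal F\setminus\{0\}\}.$$

Taking any member of least degree as the new pivot lowers the weight. Since $|\mathcal F_t|\le2|\mathcal F|$, only finitely many new weights can occur.

(a) If $|\mathcal F|=1$, then $|I|\le\|A\|_{U^1}$. Otherwise use induction in (8), apply Hölder's inequality, and let $M\to\infty$.

(b) Let $p_0$ be the member carrying $F$. We maintain two conditions.

- For every other member $p$, the difference $p_0-p$ is non-constant, with leading coefficient $\kappa w_p$ for some $w_p\notin K$.
- The difference $p_0-p_*$ has the largest degree $d'$ among all differences of members.

The second condition can always be arranged by the choice of pivot. If $d'=1$, apply (B2).

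Suppose $d'\ge2$, and normalise $p_*=0$. In $\mathcal F_t$ follow the unshifted copy of $F$. We have

$$p_0(n)-p(n+t)=(p_0-p)(n+t)-\big(p_0(n+t)-p_0(n)\big).$$

Outside a bounded number of values of $t$, this is non-constant, and its leading coefficient is $\kappa$ times one of

$$w_p,\qquad -d'tw_{p_*},\qquad w_p-d'tw_{p_*}.$$

These vectors lie outside $K$, again with a bounded number of exceptions, because $K$ is saturated. So the first condition persists.

If some member of $\mathcal F_t$ has a leading term different from that of $p_0$, take such a member of least degree as pivot. The second condition holds and the weight falls. Otherwise all differences have degree below $d'$, and any pivot satisfying the second condition lowers the weight.

Finally, fix $M$ so large that the exceptional terms contribute less than $\varepsilon^2/4$ to (8). The other terms involve finitely many lists of vectors, independent of $\kappa$ and of the lower coefficients. By induction, $|I|\le\varepsilon$ whenever finitely many of the stated seminorms are below some fixed $\delta>0$. Take $C=1/\delta$. ∎

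## 7. Separating different directions

**Lemma 9.** Let $H$ and $\mathcal L=(L_1,\dots,L_e)$ be admissible, with no $L_l$ contained in $H$. Suppose that $F\in L^\infty(\mathcal N_H)$ satisfies $\int F\,d\lambda=0$ and

$$\|F\|_{\mathbb Zw_1,\dots,\mathbb Zw_s}=0\qquad\text{for all }s\text{ and all }w_1,\dots,w_s\in V\setminus H.$$

Then $\int\rho_H(F)\,\mathcal D'_{\mathcal L}(g)\,d\lambda'=0$ for all inputs $g$.

*Proof.* We may assume that $|F|\le1$ and that the inputs are polynomials bounded by $1$. Take $P_i$ as in (7), with corner parameters absent from $g$. Adjoin new parameters for a generic tuple $\delta$ of $\mathcal L$, and put $R=C_\delta(g)$. We must show that $\lambda'(P_iR)\to0$.

*Step 1: a change of frame.* A group is not the union of two proper subgroups, so $L_l\not\subseteq H\cup V$. After scaling, we can choose $(b,v)\in H$ and $(b,v_l)\in L_l\setminus H$ with a common $b>0$. For large $j$, write $q_j=a_j+bW_j\tilde q_j$ with $\tilde q_j\in\mathbb Z[n]$. For $P\in\mathcal P$, define functions on $X_j$ by

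$$P\langle n\rangle=T^{W_j\tilde q_j(n)v}P(q_j(n),\cdot).$$

By (6), there are 1-bounded functions $R_l$ on $X_j$ with

$$R\langle n\rangle=\prod_{l=1}^eU_l^{\tilde q_j(n)}R_l,\qquad U_l=T^{W_j(v-v_l)}\sigma_l, \tag{9}$$

where $\sigma_l$ shifts only the parameters of $\delta_l$. Similarly, for a corner product $P\in\mathcal P_H$, there are uniformly bounded $Q_l$ with

$$P\langle n\rangle=\prod_l(\sigma'_l)^{\tilde q_j(n)}Q_l, \tag{10}$$

where the $\sigma'_l$ shift only the corner parameters of $P$.

Consider the families, indexed by $j$ and $n$, of the form

$$\mathbb E_t\prod_\alpha P^\alpha\langle n+\ell_\alpha(t)\rangle ,$$

where $P^\alpha\in\mathcal P$ and the $\ell_\alpha$ are linear forms with non-negative integer coefficients. They span a commutative algebra of bounded families, with the positive functional

$$\varphi(A)=\lim_j\mathbb E_n\int_{X_j}A(n).$$

By Gelfand's theorem we may regard them as random variables on one probability space. Identify $P$ with $P\langle\cdot\rangle$, so that $\varphi(P)=\lambda'(P)$.

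Let $\mathcal S$ be the unital subalgebra spanned by the families in which every $P^\alpha$ is $R$ and every $\ell_\alpha$ is non-zero. Let $R^\flat$ be the conditional expectation of $R$ on the $\sigma$-algebra generated by $\mathcal S$.

*Step 2: $\varphi(P_iR)=\varphi(P_iR^\flat)$.* Let $S\in\mathcal S$ tend boundedly to $R^\flat$ in $L^2(\varphi)$, and put $A=R-S$. The family

$$A^*(n)=\mathbb E_{t\in\mathbb Z^s}\prod_{\omega\ne0}A(n+\omega\cdot t)$$

lies in $\mathcal S$ and is uniformly bounded. Hence, for every $s$,

$$\lim_j\|A\|_{U^s}^{2^s}=\varphi(AA^*)=\varphi\big((R^\flat-S)A^*\big)\longrightarrow0.$$

The functions $A(n)$ are invariant under shifts of the corner parameters of $P_i$. So (10) and Lemma 8(a) give $\varphi(P_iA)\to0$ for each fixed $i$, as required.

*Step 3: $\varphi(P_iS)\to0$ as $i\to\infty$, for each $S\in\mathcal S$.* For $S=1$ this follows from $\int F\,d\lambda=0$. Otherwise we may take

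$$S(n)=\mathbb E_t\prod_\alpha R\langle n+\ell_\alpha(t)\rangle.$$

Replace $t$ by $t+x\mathbf 1$, where $\mathbf 1=(1,\dots,1)$, and average first over $x\in\mathbb Z$.

Let $\kappa_j$ be the leading coefficient of $\tilde q_j$. By (9), the exponents of the $U_l$ are polynomials in $x$ of degree $d$, with non-zero leading coefficients $\kappa_j\ell_\alpha(\mathbf 1)^d$. Apply Lemma 8(b) to $\frac12P_i\langle n\rangle$, with

$$K=\Big\{u\in\mathbb Z^e:\sum_lu_l\,(0,v-v_l)\in H\Big\}.$$

This subgroup is saturated and contains no standard basis vector.

The $\sigma_l$ fix $P_i\langle n\rangle$. So for each $\varepsilon>0$ we obtain

$$|\varphi(P_iS)|\le\varepsilon+C\sum_{(w_1,\dots,w_s)}\lim_j\Big(\mathbb E_n\|P_i(q_j(n),\cdot)\|^{2^s}_{T^{\kappa_jW_jw_1},\dots,T^{\kappa_jW_jw_s}}\Big)^{1/2^s}.$$

The sum is over finitely many tuples from $V\setminus H$, where we identify $V$ with $\mathbb Z^k$. Neither these tuples nor $C$ depend on $i$.

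Now apply Lemma 7 to

$$\prod_{\eta\in\{0,1\}^s}\tau_{\eta_1h'_1w_1+\dots+\eta_sh'_sw_s}P_i\in\mathcal P_H,$$

with the new parameters $h'_l$ ranging over $\kappa_jW_j\mathbb Z$. It shows that each limit in the sum equals $\|P_i\|_{\mathbb Zw_1,\dots,\mathbb Zw_s}$. This tends to zero by (7) and the hypothesis on $F$, which proves Step 3.

Since the $P_i$ are uniformly bounded, Step 3 gives $\varphi(P_iR^\flat)\to0$. Step 2 completes the proof. ∎

For $r\ge1$, let $\mathfrak S_r$ be the set of admissible tuples whose members all have rank at least $r$. Put $\mathcal K_r=\mathcal Y_{\mathfrak S_r}$. By (B1), this is the join of a directed family of box factors.

**Proposition 10.** If $\mathfrak S_{r+1}$ is good, it remains good after adjoining all tuples $(H,\dots,H)$ with $H$ admissible of rank $r$.

*Proof.* Write $\mathcal K=\mathcal K_{r+1}$, and let $\rho$ be given by Lemma 6. We must show that

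$$\int\rho(y)\prod_i\rho_{H_i}(F_i)\,d\lambda'=\int y\prod_iF_i\,d\lambda \tag{11}$$

for distinct admissible $H_i$ of rank $r$, $F_i\in L^\infty(\mathcal N_{H_i})$ and $y\in L^\infty(\mathcal K)$.

By (B3), $E(F_i|\mathcal K)$ is $\mathcal N_{H_i}$-measurable. Moreover, $L^2(\mathcal K\cap\mathcal N_{H_i})$ is spanned by dual functions along $(H_i,\dots,H_i)$ with $\mathcal K$-measurable inputs. So $\rho$ and $\rho_{H_i}$ agree on this intersection, and (11) holds when every $F_i$ is $\mathcal K$-measurable.

It remains to show that both sides vanish when, say, $E(F_1|\mathcal K)=0$. Let $\mathcal L$ be any tuple of subgroups, none contained in $H_1$. Adding any of them to $H_1$ raises its rank. So (B3) and (B5) give

$$\mathcal N_{H_1}\cap\mathcal Z_{\mathcal L}\subseteq\mathcal K.$$

By (B3), $E(F_1|\mathcal Z_{\mathcal L})$ is measurable for this intersection, and is therefore orthogonal to $F_1$. Hence it is zero, and $\|F_1\|_{\mathcal L}=0$.

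Approximate $y$ and the other $F_i$ by combinations of dual functions along their defining tuples. Each resulting product is a dual function along a tuple with no member contained in $H_1$. So the right side of (11) vanishes. The left side vanishes by Lemma 9. ∎

## 8. The compact step

**Lemma 11.** Let $\mathcal H=(H_1,\dots,H_t)$ with $t\ge2$. Suppose that a factor $\mathcal Y$ contains the box factor of every proper non-empty subtuple. If $y\in L^\infty(\mathcal Y)$, then $\int y\,\mathcal D_{\mathcal H}(g)\,d\lambda$ is unchanged when every $g_\omega$ is replaced by $E(g_\omega|\mathcal Y)$.

*Proof.* We prove the same assertion for the cube integral of $\prod_{\omega\in S}g_\omega(z_\omega)$. Here $S\subseteq\{0,1\}^t$ is upward closed, and $g_0$ is $\mathcal Y$-measurable if $0\in S$. We induct on $|S|$; the case $|S|=1$ is clear.

Choose a minimal $\omega\in S$, and put $\mathcal H_\omega=(H_i:\omega_i=0)$. Every other $\eta\in S$ has $\eta_i=1$ and $\omega_i=0$ for some $i$. The action of $\mathbf H_i$ on the face with $i$-th coordinate $0$ moves $z_\omega$ and fixes $z_\eta$. By (B2), the integral therefore depends on $g_\omega$ only through $E(g_\omega|\mathcal Z_{\mathcal H_\omega})$.

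This projection is $\mathcal Y$-measurable, and it is the same for $g_\omega$ and for $E(g_\omega|\mathcal Y)$. By (B3), it equals a $\bigotimes\mathcal Y$-measurable function of the other vertices of the face $\{\eta\ge\omega\}$. Approximate that function by sums of products, absorb them into the other inputs, and apply induction to $S\setminus\{\omega\}$. ∎

**Proposition 12.** Let $\mathfrak S\supseteq\mathfrak S_{r+1}$ be good. Let $\mathcal H=(H_1,\dots,H_t)$ be admissible, with $t\ge2$, and suppose that its proper non-empty subtuples belong to $\mathfrak S$. If $U=H_1+\dots+H_t$ has rank at least $r+1$, then $\mathfrak S\cup\{\mathcal H\}$ is good.

*Proof.* Put $\mathcal Y=\mathcal Y_{\mathfrak S}$, $\mathcal X=\mathcal Y\vee\mathcal Z_{\mathcal H}$ and $U_0=U\cap V$.

*Step 1: finite-rank modules.* Suppose that $f$ is bounded and $\mathbb E_{u\in\mathbf H_i}\|E(f\cdot\tau_uf|\mathcal Y)\|_2^2=0$. The recursion in (B1) gives $\|f\|_{\mathcal H}=0$. By (C1), $\mathcal X$ is therefore a compact extension of $\mathcal Y$ for each $\mathbf H_i$.

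The functions $g_1,\dots,g_l$ in (C2) may be projected to $\mathcal X$. Applying (C2) successively to $\mathbf H_1,\dots,\mathbf H_t$ then shows that the extension is compact for $\mathbf U$. Thus $L^2(\mathcal X)\ominus L^2(\mathcal Y)$ is spanned by $\mathbf U$-invariant modules of finite rank.

By relative Gram–Schmidt, such a module has a generating *frame* $\phi_1,\dots,\phi_l$ with

$$E(\phi_\alpha\phi_\beta|\mathcal Y)=\delta_{\alpha\beta}1_{E_\alpha},$$

where $E_\alpha$ is the invariant set on which the rank is at least $\alpha$. A translate of a frame is another frame, related to it by a $\mathcal Y$-measurable orthogonal matrix. Hence $\sum\phi_\alpha^2$ is $\mathbf U$-invariant.

Since $\mathcal Z_{(U)}\subseteq\mathcal K_{r+1}\subseteq\mathcal Y$, this sum equals its conditional expectation on $\mathcal Y$, which is at most $l$. So the frames are bounded.

*Step 2: two joinings.* It suffices to prove

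$$\int\mathcal D'_{\mathcal L}(y)\,\mathcal D'_{\mathcal H}(g)\,d\lambda'=\int\mathcal D_{\mathcal L}(y)\,\mathcal D_{\mathcal H}(g)\,d\lambda \tag{12}$$

for admissible $\mathcal L$, $y_\eta\in L^\infty(\mathcal Y)$ and $g_\omega\in L^\infty(\mathcal X)$.

Take one copy of $\Omega$ for each non-zero vertex of the $\mathcal L$-cube, and one for each non-zero vertex of the $\mathcal H$-cube. With arbitrary inputs, the two sides of (12) define probability measures $\nu'$ and $\nu$ on this product. They have the following properties.

- All their one-coordinate marginals equal $\lambda$, by (2).
- They agree on $\mathcal Y^*=\bigotimes\mathcal Y$, by Lemma 6.
- They are invariant under the group $\Gamma$ generated by the diagonal action of $\mathbf U_0$ and the actions on the upper faces of both cubes.

The last property follows from $\mathbf V$-invariance and unimodular changes of parameters. Note that $\Gamma$ acts on each $\mathcal H$-coordinate through $\mathbf U$.

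The measure $\nu$ is a marginal of the cube measure for the concatenated tuple $\mathcal L\mathcal H$. Under $\nu$ we may therefore also refer to the base vertex $z_0$.

By (B4), every $\Gamma$-invariant function in $L^2(\nu)$ has the form $f(z_0)$, where $f$ is $\mathbf U_0$-invariant and $\mathcal Z_{\mathcal L\mathcal H}$-measurable. Now $U_0\subseteq V$ has rank at least $r$. So $U_0+L$ has rank at least $r+1$ for every admissible $L$. By (B5), $f$ is $\mathcal K_{r+1}$-measurable. Hence

$$\text{every }\Gamma\text{-invariant function in }L^2(\nu)\text{ is }f(z_0)\text{ with }f\in L^2(\mathcal Y). \tag{13}$$

*Step 3: comparison.* By (3) and Step 1, we may assume that each $g_\omega$ is a combination, with coefficients in $L^\infty(\mathcal Y)$, of a frame $(\phi_{\omega,\alpha})_\alpha$. Each frame is either $\{1\}$ or orthogonal to $L^2(\mathcal Y)$. If all the frames are $\{1\}$, then (12) follows from agreement on $\mathcal Y^*$.

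Assume that some frame is orthogonal to $L^2(\mathcal Y)$. Let $\mathcal M$ be the space of functions

$$\Psi=\sum_{\boldsymbol\alpha}B_{\boldsymbol\alpha}\prod_{\omega\ne0}\phi_{\omega,\alpha_\omega}(z_\omega),\qquad B_{\boldsymbol\alpha}\in L^\infty(\mathcal Y^*),$$

where $B_{\boldsymbol\alpha}$ vanishes unless $z_\omega\in E_{\omega,\alpha_\omega}$ for every $\omega$. This space is $\Gamma$-invariant and contains the integrand of (12).

By (B3) and Lemma 11, under $\nu$ the $\mathcal H$-coordinates are relatively independent over $\mathcal Y^*$. Therefore

$$\|\Psi\|_{L^2(\nu)}^2=\sum_{\boldsymbol\alpha}\|B_{\boldsymbol\alpha}\|_{L^2(\nu)}^2.$$

The same lemma shows that $\mathcal M$ is orthogonal to every $f(z_0)$ with $f\in L^2(\mathcal Y)$. In particular, $\int\Psi\,d\nu=0$.

The frames are bounded and $\nu'=\nu$ on $\mathcal Y^*$. Hence

$$\Big|\int\Psi\,d\nu'\Big|\le C\sum_{\boldsymbol\alpha}\|B_{\boldsymbol\alpha}\|_{L^2(\nu)}\le C'\|\Psi\|_{L^2(\nu)}.$$

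So integration against $\nu'$ extends to a bounded $\Gamma$-invariant functional on the closure $\overline{\mathcal M}\subseteq L^2(\nu)$. Its Riesz representative lies in $\overline{\mathcal M}$ and is $\Gamma$-invariant. By (13) it is also orthogonal to $\overline{\mathcal M}$, so it is zero. Both sides of (12) vanish. ∎

## 9. Conclusion

**Proof of Proposition 5.** The set $\mathfrak S_{k+2}$ is empty, hence good. Suppose that $\mathfrak S_{r+1}$ is good. Adjoin the constant tuples of rank $r$ by Proposition 10.

Every remaining tuple in $\mathfrak S_r$ contains two distinct saturated subgroups of rank at least $r$. The sum of its members thus has rank at least $r+1$. Goodness passes to increasing unions, so Proposition 12 lets us adjoin these tuples, by induction on their length. Hence $\mathfrak S_r$ is good, and eventually $\mathfrak S_1$ is good.

Let $F_i\in\mathcal P$ be the coordinate $T_i^mf_i$. Let $L_i=\mathbb Z(1,-e_i)$, where $e_0=0$ and $e_1,\dots,e_k$ is the standard basis. The group $\mathbf L_i$ fixes $F_i$ identically, so both $\mathcal D_{(L_i)}(F_i)$ and $\mathcal D'_{(L_i)}(F_i)$ equal $F_i$. Goodness gives

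$$\lambda'\Big(\prod_iF_i\Big)=\lambda\Big(\prod_iF_i\Big),$$

which is the proposition. ∎

**Proof of Theorem 1.** Put $\Phi_j(a)=\mathbb E_n\prod_{i=1}^k T_i^{a+j!n}f_i$. This is locally constant in $a$. By Lemma 4 in two variables, $\langle\Phi_j(a),\Phi_{j'}(a)\rangle$ converges uniformly as $j,j'\to\infty$. So $\Phi_j$ converges uniformly in $L^2$ to a continuous $\Phi$, and $\bar c=\langle f_0,\Phi\rangle$.

In Proposition 5, the sequences $a_j,q_j$ and the ultrafilter were arbitrary. Thus, for each $d\ge1$,

$$\sup\big\{|\mathbb E_nc(q(n))-\bar c(b)|:\ b\in\mathbb Z,\ q\in b+W_j^2\mathbb Z[n],\ \deg q=d\big\}\longrightarrow0.$$

Apply this to $q(n)=p(n_0+W_j^2n)$, and average over $0\le n_0<W_j^2$. Letting $j\to\infty$ gives

$$\mathbb E_nc(p(n))=\int_{\widehat{\mathbb Z}}\bar c(p(z))\,dz.$$

Since $f_0$ is arbitrary and the $L^2$-limit exists, (1) follows. ∎

**Proof of Theorem 2.** The only constant intersective polynomial is $0$, for which recurrence is trivial. So let $p$ be non-constant, and take every $f_i=1_A$.

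The uniform form of the Furstenberg–Katznelson theorem [FuK, BHMP] bounds the limit of the linear averages below by some $\delta>0$ depending only on $k$ and $\mu(A)$. Applying it to $T_1^{j!},\dots,T_k^{j!}$ gives $\bar c(0)\ge\delta$.

The function $\bar c\circ p$ is continuous and non-negative, and it is at least $\delta$ at a root of $p$. Its integral is therefore positive, and (1) gives the recurrence statement. Furstenberg's correspondence principle gives the configurations in $E$, since $p$ has only finitely many integer zeros. ∎

**Proof of Corollary 3.** For part 1, choose an integer vector $u$ at which the top homogeneous part of $p$ is non-zero. Then $t\mapsto p(n+tu)$ is non-constant for every $n$. Apply (1) in $t$ and average over $n$.

For part 2, let $W$ be the product of the primes below $w$. By [FHK, Proposition 3.6], the limit of a polynomial multiple average along the primes is the limit, as $w\to\infty$, of its limits along the integers coprime to $W$. By (1) on each residue class, the latter is the mean of $\Phi\circ p$ over those $z\in\widehat{\mathbb Z}$ that are units modulo $W$. These means converge to the Haar integral over $\widehat{\mathbb Z}^\times$.

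In both parts, positivity follows as in Theorem 2. ∎
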